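\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Tl}{\mathcal{T}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\Co}{\mathsf{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Steady states of the damped stochastic NLS]{Smoothness and uniqueness of statistically steady states for the weakly damped stochastic Schr\"odinger equation on compact three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

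\begin{document}

\begin{abstract}
We consider the defocusing cubic Schr\"odinger equation on a closed Riemannian three-manifold, with arbitrarily weak linear damping and an additive noise that is white in time and smooth in space. The flow does not smooth. We prove that every invariant probability measure on the energy space is nevertheless concentrated on $C^\infty$. On the torus, where the best available regularity was $H^{2-}$, and on the sphere, every Sobolev norm has a stretched exponential moment. If a sufficiently large finite set of modes is forced, then on any closed three-manifold the invariant measure is unique and attracts all solutions at a stretched exponential rate. Regularity is transferred to the solution from a smooth copy steered by a finite-dimensional control. The estimates needed for this are critical in dimension three. We close them by a shift into complex time and a summability property of the energy flux.
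\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $M$ be a smooth compact connected Riemannian manifold of dimension three, without boundary. This paper concerns the equation
\begin{equation}\label{eq:nls}
\d u=\big(i\Delta u-i|u|^2u-\gamma u\big)\d t+\d\zeta,\qquad u(0)=u_0\in H^1(M).
\end{equation}
Here $u$ is complex valued, $\Delta$ is the Laplace--Beltrami operator, $\gamma>0$ is an arbitrary damping coefficient, and $\zeta$ is a Wiener process with values in $C^\infty(M)$. Equation \eqref{eq:nls} is a basic model of driven nonlinear waves, and its invariant probability measures describe their statistically steady states.

The nonlinearity can move energy to arbitrarily small scales, and the damping acts no more strongly there than it does at large scales. It is therefore not evident how fast the energy spectrum of a steady state decays. For $M=\mathbb T^3$, Liu, Lu and Shi \cite{LLS} recently proved that invariant measures are concentrated on $H^s$ for every $s<2$. For a general three-manifold we know of no result on their regularity or uniqueness at small damping. We settle the regularity question for every $M$, every $\gamma>0$ and every smooth noise. The same estimates then give uniqueness when finitely many modes are forced.

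\subsection{Overview of the main results}

\begin{theorem}\label{thm:informal}
For every $\gamma>0$, equation \eqref{eq:nls} has an invariant probability measure on $H^1(M)$, and each such measure $\mu$ satisfies $\mu(C^\infty(M))=1$. If $M$ is $\mathbb T^3$ or $\mathbb S^3$, all Sobolev norms have moments of all orders under $\mu$. For any $M$, if the noise acts on a sufficiently large finite number of eigenfunctions, then $\mu$ is unique, and the law of every solution converges to it in the Wasserstein distance of $H^1$ at a rate $\exp(-t^\beta)$, $\beta>0$.
\end{theorem}

The precise statements are Theorems \ref{thm:wp}, \ref{thm:reg} and \ref{thm:mix}. On the torus they imply that the stationary spectrum $\int|\hat u(k)|^2\mu(\d u)$ decays faster than any power of $|k|$. Thus, at fixed damping, no power law extends to infinite wave number, even though the equation has no viscosity.

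\subsection{Previous related literature and methodology of proofs}

Debussche and Odasso \cite{DO} proved polynomial mixing for the one-dimensional equation on an interval. Recent one-dimensional results include \cite{NP} on the line, and \cite{CXZ}, where bounded noise is shown to produce a smooth mixing measure. On $\mathbb R^2$ and $\mathbb R^3$, uniqueness and mixing were proved for large damping in \cite{BFZ,NS}. For the deterministic equation on $\mathbb T^2$, asymptotic smoothing is due to Goubet \cite{Goubet}.

The closest work is \cite{LLS}. Besides the $H^{2-}$ regularity, which comes from the resonance structure of $\mathbb T^3$, it establishes mixing of every polynomial order under a saturation condition on the noise. Our regularity theorem applies to that measure. Our mixing theorem has a faster rate and holds in any geometry, but it requires more forced modes than \cite{LLS}.

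Our strategy is taken from the work of Glatt-Holtz, Martinez and Nguyen on the Coleman--Gurtin equation \cite{GMN}, which develops an idea of Glatt-Holtz, Martinez and Richards \cite{GMR}. One runs a copy $v$ of the equation from smooth data and feeds back the low modes of $v-u$. The feedback should force $v-u\to0$ in a weak norm, while leaving intact a recursive family of Lyapunov bounds for the high norms of $v$. Invariance then passes these bounds to $\mu$. In \cite{GMN} both properties rest on diffusion, which is absent from \eqref{eq:nls}.

On a general manifold, the available substitute is the Strichartz estimate of Burq, G\'erard and Tzvetkov \cite{BGT}. It loses half a derivative, and this makes the cubic equation critical in $H^1$. In particular, solutions are not known to lie in $L^2_tL^\infty_x$. The bounds on higher norms obtained in \cite{PTV} are exponential in time, so a small damping does not compensate for them. We deal with this in three steps.

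First, as is also observed in \cite{LLS}, the only term that can increase the $L^2$ norm of $w=v-u$ is $\operatorname{Im}\int uv\bar w^2$. We extend the four factors by the heat flow and shift the time integral into the complex plane. This is a form of the normal form method \cite{Shatah} which needs no information on the spectrum. The remainder is critical, but it is multiplied by the \emph{high-frequency part} of the energy of $u$ and $v$. The same identity controls the higher Sobolev norms.

Second, we show that this part of the energy is small on average. The energy fluxes through the dyadic scales are summable, so the energy above frequency $N$ is of order $1/\log N$. The commutator estimate behind this follows the proof of energy conservation in Onsager's conjecture \cite{CET}, in the heat flow version of \cite{IO}.

Third, the resulting contraction rate depends on the energy of $v$, which must be bounded independently of the strength of the feedback. We therefore start $v$ very close to $u_0$, and turn the feedback off before it becomes large. The probability of ever turning it off tends to zero with the initial distance.

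Mixing follows from the same control by a generalized coupling argument in the spirit of \cite{HMS,BKS}. The energy method of \cite{Ball} upgrades the convergence to $H^1$.

\subsection{Organization of the paper}

Section \ref{sec:results} contains the assumptions and the theorems. Sections \ref{sec:path} and \ref{sec:moments} establish the pathwise and the probabilistic estimates. Regularity is proved in Section \ref{sec:reg} and mixing in Section \ref{sec:mix}. Appendix \ref{app:wp} constructs the solutions, and Appendix \ref{app:aux} collects the linear estimates.

\section{Assumptions and statements of main results}\label{sec:results}

\subsection{Functional setting}

Function spaces are complex valued and are regarded as real vector spaces, with $\la f,g\ra=\operatorname{Re}\int_Mf\bar g$. We write $\|\cdot\|_p$ for the norm of $L^p(M)$ and $\|\cdot\|=\|\cdot\|_2$. Let $\Lambda=(1-\Delta)^{1/2}$ and $\|f\|_{H^m}=\|\Lambda^mf\|$. For $1<p<\infty$, the norm $\|\Lambda f\|_p$ is equivalent to that of $W^{1,p}$. We denote by $P_N$ the orthogonal projection onto the eigenspaces of $-\Delta$ with eigenvalue at most $N^2$.

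The heat semigroup $S_s=e^{s\Delta}$ is a contraction on every $L^p$, and
\begin{equation}\label{eq:heat}
\|S_sf\|_q\le Cs^{-\frac32(\frac1p-\frac1q)}\|f\|_p,\qquad p\le q,\quad 0<s\le1 .
\end{equation}
Set $F(u)=|u|^2u$ and
\[
\En(u)=1+\tfrac12\|\nabla u\|^2+\tfrac14\|u\|_4^4,\qquad \Tl_s(u)=\En(u)-\En(S_su).
\]
Then $\En'(u)=-\Delta u+F(u)$ and $\|u\|_{H^1}^2\le C\En(u)$. Both $\|\nabla S_su\|$ and $\|S_su\|_4$ decrease with $s$. Hence $\Tl_s(u)$ is nonnegative and nondecreasing in $s$. It measures the energy at frequencies above $s^{-1/2}$.

Fix a real $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[-1,1]$. For $h\in(0,1]$ put $K_j=2^j/h$ and
\[
\Delta_0=\chi(K_0^{-2}\Delta),\qquad \Delta_j=\chi(K_j^{-2}\Delta)-\chi(K_{j-1}^{-2}\Delta)\quad(j\ge1),\qquad
[f]_h^2=\sum_{j\ge0}K_j^{-1}\|\Delta_jf\|_6^2 .
\]
The properties of this Besov norm that we need are listed in Lemma \ref{lem:besov}.

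\subsection{Well-posedness}

Let $B_k$, $k\ge1$, be independent real Brownian motions with respect to a filtration $(\Fc_t)$. Our standing assumption is the following.

\medskip
\noindent\textbf{(Q1)} $\zeta=\sum_kq_kB_k$, where $\sum_k\|q_k\|_{H^m}^2<\infty$ for every $m$.
\medskip

A solution of \eqref{eq:nls} is an adapted process with paths in $C([0,\infty);L^2)\cap L^\infty_{\rm loc}([0,\infty);H^1)$ which satisfies the integrated equation in $H^{-1}$.

\begin{theorem}\label{thm:wp}
Assume {\rm(Q1)}. For every $u_0\in H^1$, equation \eqref{eq:nls} has a unique solution. The solutions define Markov transition probabilities $\Pc_t(u_0,\cdot)$ on $H^1$, which admit an invariant probability measure.
\end{theorem}

The proof is given in Appendix \ref{app:wp}.

\subsection{Regularity of invariant probability measures}

Smoothness requires no further hypothesis. We obtain stronger moments under the following condition on the manifold.

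\medskip
\noindent\textbf{(M1)} For some $\sigma\in(0,\frac38)$, one has $\|e^{it\Delta}f\|_{L^4([0,1]\times M)}\le C\|f\|_{H^\sigma}$.
\medskip

This estimate holds for every $\sigma>\frac14$ on $\mathbb T^3$ \cite{Bourgain} and on the round sphere $\mathbb S^3$ \cite{BGT}.

\begin{theorem}\label{thm:reg}
Assume {\rm(Q1)} and let $\gamma>0$. There is $\alpha_0>0$ such that every invariant probability measure $\mu$ on $H^1$ satisfies
\begin{equation}\label{eq:reg1}
\int\exp\Big\{\big(\log(1+\|u\|_{H^m})\big)^{\alpha_0}\Big\}\,\mu(\d u)\le C_m,\qquad m\ge1 .
\end{equation}
In particular $\mu(C^\infty(M))=1$. If {\rm(M1)} holds, there are $\alpha_m>0$ such that
\begin{equation}\label{eq:reg2}
\int\exp\big\{\|u\|_{H^m}^{\alpha_m}\big\}\,\mu(\d u)\le C_m,\qquad m\ge1 .
\end{equation}
The constants do not depend on $\mu$.
\end{theorem}

We do not know whether polynomial moments hold without (M1).

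\subsection{Uniqueness and mixing}

Lemma \ref{lem:drift} below produces a number $N_0$ which depends only on $M$, $\gamma$ and an upper bound for $\sum_k\|q_k\|^2_{H^4}$. The next condition can therefore be met with finitely many Brownian motions.

\medskip
\noindent\textbf{(Q2)} The real linear span of the $q_k$ contains $P_{N_0}L^2$.
\medskip

Let $\mathcal W$ be the quadratic Wasserstein distance associated with the norm of $H^1$.

\begin{theorem}\label{thm:mix}
Assume {\rm(Q1)} and {\rm(Q2)}. Then the invariant probability measure $\mu$ is unique, and there are $C,\beta>0$ such that
\[
\mathcal W\big(\Pc_t(u_0,\cdot),\mu\big)\le C\exp\big\{C\En(u_0)-t^\beta\big\},\qquad u_0\in H^1,\quad t\ge0 .
\]
\end{theorem}

\section{Pathwise estimates}\label{sec:path}

This section is deterministic. Constants depend only on $M$ and $\gamma$ unless indicated otherwise. We define $\kappa>0$ by $e^{-2\kappa}=(1+2\gamma)^{-1/4}$.

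\begin{definition}\label{def:traj}
Let $0<T\le1$. A \emph{trajectory} on $[0,T]$ is a function $u\in C([0,T];L^2)\cap L^\infty(0,T;H^1)$, together with a \emph{driver} $Z\in C^{1/3}([0,T];H^4)$ with $Z(0)=0$, such that $y=u-Z$ solves
\begin{equation}\label{eq:y}
\partial_ty=i\Delta y+g,\qquad g=i\Delta Z-iF(u)-\gamma u .
\end{equation}
It is \emph{smooth} if $u,Z\in C([0,T];H^m)$ for all $m$.
\end{definition}

Below, $R$ and $\eta_h\le R$ denote any numbers such that the one or two trajectories under consideration satisfy
\begin{equation}\label{eq:Reta}
2+\sup_t\|u\|_{H^1}+\|Z\|_{C^{1/3}H^4}\le R,\qquad \sup_t\big(\|\nabla u\|^2-\|\nabla S_{h^2}u\|^2\big)\le\eta_h^2 .
\end{equation}
Since $H^1\subset L^6$, H\"older's inequality gives
\begin{equation}\label{eq:g}
\|g\|+\|\Lambda g\|_{6/5}\le CR^3 .
\end{equation}
Both $xe^{-2x}$ and $(1-e^{-x})^2$ are at most $1-e^{-2x}$ for $x\ge0$. By the spectral theorem, for $s\le h^2$,
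\begin{equation}\label{eq:small}
s^{1/2}\|\Delta S_sy\|+\|\Lambda(1-S_{h^2})y\|\le C(\eta_h+hR).
\end{equation}
For an interval $J\subset[0,T]$ we write
\[
\delta_h(J)=R\eta_h|J|+R^8h^{1/6},\qquad \delta_h=R\eta_h+R^8h^{1/6}.
\]
The following lemma is the basis of all estimates in this section.

\begin{lemma}\label{lem:shift}
Let $u,v$ be trajectories and $h\in(0,1]$. Let $w\in C(J;L^2)\cap L^\infty(J;H^1)$ solve $\partial_tw=i\Delta w+G_1+G_2$, and suppose that
\[
\sup_J\|w\|+R^{-2}\|G_1\|_{L^2(J;L^{6/5})}+h^{3/4}\|G_2\|_{L^2(J;L^2)}\le X .
\]
Then
\begin{equation}\label{eq:shift}
\Big|\int_J\int_Muv\bar w^2\Big|\le CR^2h^{-1}\int_J\|S_{h^2/2}w\|^2\d t+C\delta_h(J)X^2 .
\end{equation}
\end{lemma}

\begin{proof}
Extend the driver $Z$ of $u$ by zero to negative times. For $0<s\le h^2$ put
\[
\tilde Z(t,s)=\frac1s\int_{t-s}^tZ(r)\d r,\qquad U(t,s)=S_sy(t)+\tilde Z(t,s),\qquad W(t,s)=S_sw(t).
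\]
Define $V$ from $v$ in the same way as $U$ from $u$. Then $\|U\|_6+\|V\|_6\le CR$. With $D=\partial_t+i\partial_s$ we have
\[
D\overline W=\overline{S_s(G_1+G_2)},\qquad DU=(2i\Delta S_sy+S_sg)+D\tilde Z .
\]
By \eqref{eq:g}, \eqref{eq:small} and the H\"older continuity of $Z$,
\begin{equation}\label{eq:DU}
\|2i\Delta S_sy+S_sg\|\le Cs^{-1/2}(\eta_h+hR^3),\qquad \|D\tilde Z\|_\infty\le CRs^{-2/3}.
\end{equation}

Let $\Phi(t,s)=\int_MUV\overline W^2$. As $s\to0$, it converges boundedly to $\int_Muv\bar w^2$, because all factors converge in $L^4$. Integrating $D\Phi$ over $J\times(0,h^2)$, we find
\begin{equation}\label{eq:stokes}
\Big|\int_J\int_Muv\bar w^2\Big|\le\int_J|\Phi(t,h^2)|\d t+2\sup_{t\in J}\int_0^{h^2}|\Phi|\d s+\int_J\int_0^{h^2}|D\Phi|\d s\,\d t .
\end{equation}
By \eqref{eq:heat}, $|\Phi|\le CR^2\|W\|_3^2\le CR^2s^{-1/2}\|S_{s/2}w\|^2$. So the first term of \eqref{eq:stokes} gives the first term of \eqref{eq:shift}, and the second is at most $CR^2hX^2$.

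For the third, H\"older's inequality and \eqref{eq:DU} give
\begin{align*}
|D\Phi|\le{}&CR(\eta_h+hR^3)s^{-1/2}\|W\|_6^2+CR^2s^{-2/3}\|W\|_{12/5}^2\\
&+CR^2\|W\|_6\|S_sG_1\|+CR^2\|W\|_3\|S_sG_2\|_3 .
\end{align*}
We have $\|W\|^2_{12/5}\le Cs^{-1/4}\|w\|^2$ and $\|S_sG_1\|\le Cs^{-1/2}\|G_1\|_{6/5}$. Integrating in $s$ and using \eqref{eq:B1},
\[
\int_0^{h^2}|D\Phi|\d s\le CR(\eta_h+hR^3)[w]_h^2+CR^2\Big(h^{1/6}\|w\|^2+h^{1/2}[w]_h\|G_1\|_{6/5}+h\|w\|\|G_2\|\Big).
\]
The Strichartz estimate \eqref{eq:B3} yields $\int_J[w]_h^2\le C(|J|+R^4h^{1/2})X^2$. Since $\eta_h\le R$, the time integral of the last display is at most $C\delta_h(J)X^2$.
\end{proof}

In the next two lemmas, $\eps_1=\eps_1(M,\gamma)\in(0,1)$ is a sufficiently small constant.

\begin{lemma}\label{lem:diff}
Let $N\ge1$ and $\lambda\in\{0,N\}$. Let $u,v$ be trajectories on $[0,T]$, put $w=v-u$, and suppose that their drivers satisfy $Z_v-Z_u=-\lambda\int_0^\cdot P_Nw\,\d t$. Then
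\begin{equation}\label{eq:lip}
\sup_{[0,T]}\|w\|\le e^{CR^{50}}\|w(0)\|,
\end{equation}
with $C$ independent of $N$. If $\lambda=N$, $h=N^{-2/3}$ and $\delta_h\le\eps_1$, then $\sup\|w\|\le2\|w(0)\|$, and also $\|w(1)\|\le e^{-2\kappa}\|w(0)\|$ when $T=1$.
\end{lemma}

\begin{proof}
We have $F(v)-F(u)=(|u|^2+|v|^2)w+uv\bar w$. Hence
\[
\frac{\d}{\d t}\|w\|^2+2\gamma\|w\|^2+2\lambda\|P_Nw\|^2=2\operatorname{Im}\int_Muv\bar w^2 .
\]
Apply Lemma \ref{lem:shift} on $J=[a,t]$ with $G_1=-\gamma w-i(F(v)-F(u))$ and $G_2=-\lambda P_Nw$. Note that $\|G_1\|_{6/5}\le CR^2\|w\|$. For any $h\in(0,1]$ with $\lambda h^{3/2}\le1$ we may take $X^2=C(\sup_J\|w\|^2+\lambda\int_J\|P_Nw\|^2)$. If $\delta_h(J)\le2\eps_1$, the second part of $X^2$ is absorbed by the left side, and
\begin{equation}\label{eq:diff}
\begin{aligned}
&\|w(t)\|^2+2\gamma\int_J\|w\|^2+\lambda\int_J\|P_Nw\|^2\\
&\qquad\le\|w(a)\|^2+CR^2h^{-1}\int_J\|S_{h^2/2}w\|^2+C\eps_1\sup_J\|w\|^2 .
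\end{aligned}
\end{equation}

\noindent\textbf{Case 1.} $\lambda=N$ and $R^8N^{-1/9}\le\eps_1$. Take $h=N^{-2/3}$, so that $R^8h^{1/6}\le\eps_1$. We have $\|S_{h^2/2}w\|^2\le\|P_Nw\|^2+e^{-1/h}\|w\|^2$. Moreover $CR^2h^{-1}\le h^{-3/2}=\lambda$ and $R^2h^{-1}e^{-1/h}\le C\eps_1$. Thus \eqref{eq:diff} implies
\begin{equation}\label{eq:diff2}
\|w(t)\|^2+2\gamma\int_J\|w\|^2\le\|w(a)\|^2+C\eps_1\sup_J\|w\|^2 .
\end{equation}
If $\delta_h\le\eps_1$, this holds for every $J$, and Lemma \ref{lem:elem} gives the second assertion. In general it holds for $|J|\le\eps_1R^{-2}$. By Lemma \ref{lem:elem}, $\|w\|$ at most doubles on each such interval, which gives \eqref{eq:lip}.

\smallskip
\noindent\textbf{Case 2.} $\lambda=0$ or $R^8N^{-1/9}>\eps_1$. Take $h=(\eps_1R^{-8})^6$, so that $\lambda h^{3/2}\le1$. For $|J|\le\eps_1^7R^{-50}$ we have $\delta_h(J)\le2\eps_1$ and $R^2h^{-1}|J|\le\eps_1$. So \eqref{eq:diff2} holds on these intervals, and \eqref{eq:lip} follows as before.
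\end{proof}

We turn to higher norms. The step from $H^1$ to $H^2$ is critical, and we treat it separately.

\begin{lemma}\label{lem:H2}
A smooth trajectory satisfies $\sup\|u\|_{H^2}\le e^{CR^2}(1+\|u(0)\|_{H^2})$. If $T=1$ and $\delta_h\le\eps_1$ for some $h\in(0,1]$, then
\[
\sup_{[0,1]}\|u\|_{H^2}\le2\|u(0)\|_{H^2}+2h^{-4}R,\qquad \|u(1)\|_{H^2}\le e^{-2\kappa}\|u(0)\|_{H^2}+2h^{-4}R .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:y}, the function $w=\Lambda^2y$ solves
\begin{equation}\label{eq:w}
\partial_tw=i\Delta w-\gamma w-2i|u|^2w-iu^2\bar w+f,
\end{equation}
where $|f|\le C|u||\nabla u|^2+f_0$ and $\|f_0\|\le CR^3$. Consequently
\begin{equation}\label{eq:w2}
\frac{\d}{\d t}\|w\|^2+2\gamma\|w\|^2=2\operatorname{Im}\int_Mu^2\bar w^2+2\la f,w\ra .
\end{equation}
Let $h\in(0,1]$, $J=[a,t]$ and $X=h^{-4}R+\sup_J\|w\|$. Since $\||u||\nabla u|^2\|_{6/5}\le\|u\|_6\|\nabla u\|\|\nabla u\|_6$, we have $\|\partial_tw-i\Delta w\|_{6/5}\le CR^2X$ on $J$. Also $\|S_{h^2/2}w\|\le Ch^{-1}R\le Ch^3X$. Lemma \ref{lem:shift} therefore bounds the integral over $J$ of the first term on the right of \eqref{eq:w2} by $C\delta_h(J)X^2$.

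For the second term we use $\|f\|\le CR\|\nabla u\|_6^2+CR^3$. Put $z=\Lambda(1-S_{h^2})y$, so that $[\Lambda z]_h\le2[w]_h$. By \eqref{eq:B2} and $\|\nabla S_{h^2}y\|_6\le Ch^{-1}R$,
\[
\|\nabla u\|_6^2\le C\big([z]_h[w]_h+h^{-1}[z]_h^2+h^{-2}R^2\big).
\]
From \eqref{eq:B3}, \eqref{eq:g} and \eqref{eq:small},
\[
\int_J[z]_h^2\le C(\eta_h^2|J|+hR^6),\qquad \int_J[w]_h^2\le C(|J|+hR^4)X^2 .
\]
Hence $\int_J\|\nabla u\|_6^2\le C(\eta_h|J|+h^{1/2}R^5)X+Ch^{-2}R^6$, and so $\int_J\|f\|\le C\delta_h(J)X$. Altogether,
\[
\|w(t)\|^2+2\gamma\int_J\|w\|^2\le\|w(a)\|^2+C\delta_h(J)\Big(h^{-4}R+\sup_J\|w\|\Big)^2 .
\]
If $\delta_h\le\eps_1$, we conclude by Lemma \ref{lem:elem} with $b=h^{-4}R$. For the first assertion, take $h=(\eps_1R^{-8})^6$ and apply that lemma on successive intervals of length $\eps_1R^{-2}$.
\end{proof}

Above $H^2$, each norm is driven by a power of a lower one, as in the recursion of \cite{GMN}.

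\begin{lemma}\label{lem:Hk}
Let $k\ge2$. For a smooth trajectory on $[0,1]$ set $\rho=R+\sup\|u\|_{H^2}+\sup\|Z\|_{H^{2k+2}}$. There are constants $C_k,p_k$ such that
\[
\|u(1)\|_{H^{2k}}\le e^{-2\kappa}\|u(0)\|_{H^{2k}}+C_k\rho^{p_k}.
\]
\end{lemma}

\begin{proof}
The function $w=\Lambda^{2k}y$ again solves \eqref{eq:w}. Up to terms with $L^2$ norm at most $C_k\rho^3$, the new $f$ is bounded by a sum of products $|\nabla^{a_1}u||\nabla^{a_2}u||\nabla^{a_3}u|$, where $a_1\le a_2\le a_3\le2k-1$ and $a_1+a_2+a_3\le2k$. We estimate the three factors in
\[
L^\infty\times L^\infty\times L^2\ \text{ if }a_2=0,\qquad L^\infty\times L^6\times L^3\ \text{ if }a_1=0<a_2,\qquad L^6\times L^6\times L^6\ \text{ if }a_1\ge1 .
\]
Let $X=b+\sup\|w\|$ with $b\ge\rho$. Sobolev embedding and interpolation between $H^2$ and $H^{2k}$ give
\[
\|f\|\le C_k\rho^3X^{\vartheta},\qquad \vartheta=\frac{2k-5/2}{2k-2}<1 .
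\]
Let $\eps\in(0,1)$. We may take $\eta_h\le2h\rho$, so $\delta_h\le\eps$ for $h=c(\eps)\rho^{-48}$. Also $\|S_{h^2/2}w\|\le C_kh^{-2k}R$. Choosing $b=C(k,\eps)\rho^{p_k}$ with $p_k$ large, we obtain $\|f\|\le\eps X$ and $R^2h^{-1}\|S_{h^2/2}w\|^2\le\eps X^2$. By Lemma \ref{lem:shift}, the integral of the right side of \eqref{eq:w2} over any subinterval is at most $C\eps X^2$. For small $\eps$, Lemma \ref{lem:elem} completes the proof.
\end{proof}

The last pathwise estimate concerns the energy flux through the scale $s^{1/2}$,
\[
\Pi_s(u)=\big\la\En'(S_su),\,i\big(S_sF(u)-F(S_su)\big)\big\ra .
\]
Let $\mathbb D=\{1,\frac12,\frac14,\dots\}$.

\begin{lemma}\label{lem:flux}
Every trajectory on $[0,1]$ satisfies
\begin{equation}\label{eq:flux}
\sum_{s\in\mathbb D}s^{-\nu}\int_0^1|\Pi_s(u(t))|\d t\le CR^{12}
\end{equation}
with $\nu=0$. Under {\rm(M1)}, it holds for some $\nu\in(0,\frac12)$.
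\end{lemma}

\begin{proof}
Write $u_r=S_ru$. Differentiating $S_{s-r}F(u_r)$ in $r$ gives
\[
S_sF(u)-F(S_su)=\int_0^sS_{s-r}\big(\Delta F(u_r)-F'(u_r)\Delta u_r\big)\d r .
\]
The bracket is bounded pointwise by $C|u_r||\nabla u_r|^2$. As $\|\En'(S_su)\|\le CR^3s^{-1/2}$, we obtain
\begin{equation}\label{eq:flux2}
|\Pi_s(u)|\le CR^3s^{-1/2}\int_0^s\big\||u_r||\nabla u_r|^2\big\|\d r .
\end{equation}
The integrand is at most $CR\|\nabla u_r\|_6^2$. Summing over $s\in\mathbb D$ and using \eqref{eq:B1} with $h=1$,
\[
\sum_{s\in\mathbb D}|\Pi_s(u)|\le CR^4\int_0^1r^{-1/2}\|\nabla u_r\|_6^2\d r\le CR^4\big([\Lambda y]_1^2+R^2\big).
\]
By \eqref{eq:B3} and \eqref{eq:g}, $\int_0^1[\Lambda y]_1^2\d t\le CR^6$. This proves the case $\nu=0$.

Under (M1), we instead bound the integrand in \eqref{eq:flux2} by $\|u_r\|_\infty\|\nabla u_r\|_4^2$. Lemma \ref{lem:L4} gives $\int_0^1|\Pi_s|\d t\le CR^{12}s^{3/8-\sigma}\log(2/s)$, so any $\nu<\frac38-\sigma$ will do.
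\end{proof}

\section{A priori moment estimates}\label{sec:moments}

We work with a class of processes that contains both the solutions and their controlled copies. Given $N\ge1$, call $u$ \emph{admissible} if $u(0)\in H^1$ is deterministic and $u$ solves
\begin{equation}\label{eq:adm}
\d u=\big(i\Delta u-iF(u)-\gamma u+\phi\big)\d t+\d\zeta,
\end{equation}
where $\phi$ is progressively measurable, takes values in $P_NL^2$, and satisfies $\|\phi\|_{H^4}\le1$. On $[n,n+1]$ such a process is a trajectory with driver $Z_n(t)=\zeta(n+t)-\zeta(n)+\int_n^{n+t}\phi$.

If $u(0)$ is smooth, these trajectories are smooth. Indeed, $H^m$ is an algebra for $m\ge2$, so \eqref{eq:y} has a local smooth solution, which continues as long as its $H^2$ norm is bounded. It agrees with $u$ by \eqref{eq:lip}, and Lemma \ref{lem:H2} supplies the bound.

Fix two admissible processes $u,v$, possibly equal. Let $\En_n=\En(u(n))+\En(v(n))$, and let $R_n$ be the least number satisfying \eqref{eq:Reta} for both on $[n,n+1]$. We call a sequence of nonnegative $\Fc_{n+1}$-measurable random variables $\Xi_n$ \emph{tame} if, for some $C,q\ge1$,
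\[
\E[\Xi_n^p\,|\,\Fc_n]^{1/p}\le C(p\,\En_n)^q\qquad\text{for all }p\ge2,\ n\ge0 .
\]
Here $C$ and $q$ may depend only on $M$, $\gamma$ and an upper bound for $\sum\|q_k\|_{H^4}^2$. In particular they may not depend on $N$. Sums and powers of tame sequences are tame.

\begin{lemma}\label{lem:energy}
An admissible process satisfies
\begin{equation}\label{eq:ito}
\d\En(u)=\Big(-\gamma\big(\|\nabla u\|^2+\|u\|_4^4\big)+\la\En'(u),\phi\ra+\frac12\sum_k\En''(u)(q_k,q_k)\Big)\d t+\la\En'(u),\d\zeta\ra .
\end{equation}
For $p\ge1$ and $t\ge t'$, with $C$ independent of $N$,
\begin{equation}\label{eq:moment}
\E[\En(u(t))^p\,|\,\Fc_{t'}]^{1/p}\le e^{-\gamma(t-t')}\En(u(t'))+Cp^2 .
\end{equation}
Moreover, $(R_n)$ is tame.
\end{lemma}

\begin{proof}
For $s>0$, It\^o's formula applies to $\En(S_su)$. It gives \eqref{eq:ito} with $u,\phi,q_k,\zeta$ replaced by their images under $S_s$, and with the additional drift $-\Pi_s(u)$. By Lemma \ref{lem:flux}, this drift tends to zero in $L^1_{\rm loc}(\d t)$ almost surely as $s\to0$ in $\mathbb D$. The other terms converge because $S_su\to u$ boundedly in $H^1$. This proves \eqref{eq:ito}.

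We have $|\la\En'(u),\psi\ra|\le C\En(u)^{3/4}\|\psi\|_{H^1}$ and $\En''(u)(\psi,\psi)\le C\En(u)^{1/2}\|\psi\|_{H^1}^2$. The drift of $\En^p$ is therefore at most
\[
p\,\En^{p-1}\big(-2\gamma\En+C\En^{3/4}+Cp\,\En^{1/2}\big)\le-\gamma p\,\En^p+\gamma p\,(Cp^2)^p .
\]
Localization and Fatou's lemma give \eqref{eq:moment}. By \eqref{eq:ito} and the Burkholder--Davis--Gundy inequality, $\sup_{[n,n+1]}\En(u)$ is tame. The $C^{1/3}H^4$ norm of the increment of $\zeta$ has Gaussian tails, so $(R_n)$ is tame.
\end{proof}

Integrating \eqref{eq:moment}, with $\En^p$ truncated, against an invariant measure and letting $t\to\infty$, we obtain
\begin{equation}\label{eq:mumoment}
\|\En\|_{L^p(\mu)}\le Cp^2\qquad\text{for every invariant }\mu .
\end{equation}

\begin{lemma}\label{lem:tail}
There are random variables $\theta_n(s)\ge0$, $s\in\mathbb D$, such that for $0\le m\le n$,
\begin{equation}\label{eq:tail}
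\sup_{[n,n+1]}\Tl_s(u)\le e^{-2\gamma(n-m)}\Tl_s(u(m))+C\sum_{l=m}^ne^{-2\gamma(n-l)}\theta_l(s).
\end{equation}
For $\nu$ as in Lemma \ref{lem:flux}, the sequence $\Theta^\nu_n=\sum_{s\in\mathbb D}s^{-\nu}\theta_n(s)$ is tame.
\end{lemma}

\begin{proof}
Subtract the It\^o formula for $\En(S_su)$ from \eqref{eq:ito}. The damping contributes at most $-2\gamma\Tl_s(u)$, since the heat flow decreases both parts of the energy. Put $\varrho=1+\|u\|_{H^1}$. From $\|u-S_su\|\le s^{1/2}\|\nabla u\|$ and $\|\psi-S_s\psi\|_{H^2}\le s\|\psi\|_{H^4}$ we get
\begin{align*}
|\la\En'(u),\psi\ra-\la\En'(S_su),S_s\psi\ra|&\le Cs^{1/2}\varrho^3\|\psi\|_{H^4},\\
|\En''(u)(\psi,\psi)-\En''(S_su)(S_s\psi,S_s\psi)|&\le Cs^{1/2}\varrho^2\|\psi\|_{H^4}^2 .
\end{align*}
Hence
\[
\d\Tl_s(u)\le\big(-2\gamma\Tl_s(u)+|\Pi_s(u)|+Cs^{1/2}\varrho^3\big)\d t+\d\mathsf M_s,
\]
where $\mathsf M_s$ is a martingale with $\d\la\mathsf M_s\ra\le Cs\varrho^6\d t$. Iteration gives \eqref{eq:tail} with
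\[
\theta_n(s)=\int_n^{n+1}|\Pi_s(u)|\d t+Cs^{1/2}R_n^3+\sup_{t\in[n,n+1]}\Big|\int_n^te^{2\gamma(r-n)}\d\mathsf M_s(r)\Big| .
\]
Tameness follows from \eqref{eq:flux}, the Burkholder--Davis--Gundy and Minkowski inequalities, and $\sum_{s\in\mathbb D}s^{1/2-\nu}<\infty$.
\end{proof}

Now let $h=N^{-2/3}$, and let $\eta_{h,n}$ be the least number satisfying \eqref{eq:Reta} for both $u$ and $v$ on $[n,n+1]$. Define
\[
\xi_n=-2\kappa+C_*R_n^{58}\big(\eta_{h,n}+h^{1/6}\big),\qquad \Sigma_{m,n}=\sum_{j=m}^{n-1}\xi_j .
\]
On an interval where $\delta_h>\eps_1$ we have $\xi_n\ge-2\kappa+C_*\eps_1R_n^{50}$. We fix $C_*=C_*(M,\gamma)$ so large that $e^{\xi_n}$ then exceeds the general growth factors in Lemmas \ref{lem:diff} and \ref{lem:H2}. On the remaining intervals, $e^{\xi_n}\ge e^{-2\kappa}$ and $R_n\le h^{-1}$. Thus $e^{\xi_n}$ bounds the growth factor on every interval. The next lemma shows that the damping prevails on average.

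\begin{lemma}\label{lem:drift}
There are $N_0\ge1$ and $\alpha\in(0,\frac12]$, depending only on $M$, $\gamma$ and an upper bound for $\sum\|q_k\|_{H^4}^2$, such that for $N=N_0$, $0\le m<n$ and $r\ge0$,
\[
\P\big(\Sigma_{m,n}\ge r-\kappa(n-m)\big)\le C\exp\big\{e^{-\gamma m}\En_0-c(r+n-m)^\alpha\big\}.
\]
\end{lemma}

\begin{proof}
Let $L$ be the number of $s\in\mathbb D$ with $s\ge h^2$. It tends to infinity with $N$. By monotonicity, $\Tl_{h^2}$ is at most the average of $\Tl_s$ over these $L$ values. Average \eqref{eq:tail} accordingly, for both $u$ and $v$, and sum over time. With $\Theta_j^0$ now denoting the sum for the two processes, we obtain
\begin{equation}\label{eq:avg}
\sum_{j=m}^{n-1}\eta_{h,j}^2\le C\En_m+\frac CL\sum_{j=m}^{n-1}\Theta_j^0 .
\end{equation}
Since $R^{58}\eta\le L^{-1/2}R^{116}+L^{1/2}\eta^2$ and $h^{1/6}\le CL^{-1/2}$, it follows that
\begin{equation}\label{eq:Sigma}
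\Sigma_{m,n}\le-2\kappa(n-m)+CL^{1/2}\En_m+CL^{-1/2}\sum_{j=m}^{n-1}\Xi_j,\qquad \Xi_j=R_j^{116}+\Theta_j^0 .
\end{equation}

The sequence $(\Xi_j)$ is tame, say with exponent $q$. Thus $\E[\Xi_j|\Fc_j]\le C\En_j^q$. By \eqref{eq:moment}, $\E[\En_{j+1}^q|\Fc_j]\le e^{-\gamma/2}\En_j^q+C$. Summing these two inequalities gives
\[
\sum_{j=m}^{n-1}\Xi_j\le C(n-m)+C\En_m^q+\sum_{j=m}^{n-1}d_j,\qquad
d_j=\Xi_j-\E[\Xi_j|\Fc_j]+C\big(\En_{j+1}^q-\E[\En_{j+1}^q|\Fc_j]\big).
\]
No constant so far depends on $N$. We may therefore choose $N_0$ so that the term $C(n-m)$ contributes at most $\frac\kappa2(n-m)$ to \eqref{eq:Sigma}.

Put $A=e^{-\gamma m}\En_0$. By \eqref{eq:moment}, $\|d_j\|_{L^p(\P)}\le C(p+A)^{3q}$ for $j\ge m$. Burkholder's inequality now shows that $\Sigma_{m,n}\le-\frac32\kappa(n-m)+Y$, where
\[
\|Y\|_{L^p(\P)}\le C\sqrt{n-m}\,(p+A)^{3q+1},\qquad p\ge2 .
\]
The probability in question is thus at most $\big(C(p+A)^{3q+1}(r+n-m)^{-1/2}\big)^p$. Take $\alpha=1/(6q+2)$ and $p=c(r+n-m)^\alpha$ with $c$ small. If $p\ge\max(2,A)$, this bound is at most $e^{-p}$. Otherwise the assertion is trivial.
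\end{proof}

From now on $N=N_0$. Set $\V(u)=\En(u)+\log(1+\|u\|_{H^2})$.

\begin{lemma}\label{lem:rec}
Let $v$ be admissible with $v(0)$ smooth. For all integers $n\ge\V(v(0))^{2/\alpha}$ and all $r\ge0$,
\[
\P\Big(\En(v(n))+\log\big(1+\sup_{[n-1,n]}\|v\|_{H^2}\big)>r\Big)\le Ce^{-cr^\alpha}.
\]
\end{lemma}

\begin{proof}
Take $u=v$. Lemma \ref{lem:H2} gives $\|v(j+1)\|_{H^2}\le e^{\xi_j}(\|v(j)\|_{H^2}+C)$. The same bound holds for the supremum over $[j,j+1]$, up to a constant factor. Therefore
\[
\sup_{[n-1,n]}\|v\|_{H^2}\le Ce^{\Sigma_{0,n}}\|v(0)\|_{H^2}+C\sum_{m=0}^{n-1}e^{\Sigma_{m,n}} .
\]
Since $\En_0\le2n^{\alpha/2}\le2m^{\alpha/2}+2(n-m)^{\alpha/2}$, we have $e^{-\gamma m}\En_0\le C+\frac c2(n-m)^\alpha$, with $c$ from Lemma \ref{lem:drift}. So, outside an event of probability $Ce^{-c'r^\alpha}$, the inequality $\Sigma_{m,n}\le r-\kappa(n-m)$ holds for all $m<n$. The right side above is then at most $Ce^r$, because $e^{-\kappa n}\|v(0)\|_{H^2}\le C$. Finally, \eqref{eq:moment} gives $\P(\En(v(n))>r)\le Ce^{-c\sqrt r}$.
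\end{proof}

\section{Regularity of invariant probability measures}\label{sec:reg}

Let $u$ solve \eqref{eq:nls}, and let $v_0\in H^1$ satisfy $\|v_0-u_0\|\le d$ for some $d\in(0,d_0]$. We introduce the controlled system
\begin{equation}\label{eq:control}
\begin{aligned}
\d v&=\big(i\Delta v-iF(v)-\gamma v-\mathbf 1_{\{t\le\tau\}}NP_N(v-u)\big)\d t+\d\zeta,\qquad v(0)=v_0,\\
\tau&=\inf\big\{t\ge0:\|v(t)-u(t)\|\ge\sqrt d\,e^{-\kappa t}\big\}.
\end{aligned}
\end{equation}
Its solution is constructed in Appendix \ref{app:wp}. We fix $d_0<1$ so that $N(1+N^2)^2\sqrt{d_0}\le1$. The control then has $H^4$ norm at most one, so $v$ is admissible.

\begin{lemma}\label{lem:control}
The following hold, with constants independent of $u_0$, $v_0$ and $d$.
\begin{enumerate}
\item $\P(\tau<\infty)\le C\exp\{\En(u_0)+\En(v_0)-c|\log d|^\alpha\}$.
\item If $v_0$ is smooth, then for $k\ge2$ and $r\ge2$,
\[
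\limsup_{n\to\infty}\P\big(\|v(n)\|_{H^{2k}}>r\big)\le\pi_k(r):=C_k\exp\{-c_k(\log r)^\alpha\}.
\]
Under {\rm(M1)} one may take $\pi_k(r)=C_k\exp\{-r^{c_k}\}$.
\end{enumerate}
\end{lemma}

We first deduce the theorem, by the transfer argument of \cite{GMN}.

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Fix $u_0\in H^1$ and $K\ge1$. Given $d$, take $v_0=S_su_0$ with $s>0$ so small that $\|v_0-u_0\|\le d$. Then $v_0$ is smooth and $\En(v_0)\le\En(u_0)$. On $\{\tau=\infty\}$,
\[
\|P_Ku(n)\|_{H^{2k}}\le\|v(n)\|_{H^{2k}}+(1+K^2)^ke^{-\kappa n}.
\]
Therefore
\[
\limsup_{n\to\infty}\P\big(\|P_Ku(n)\|_{H^{2k}}>r+1\big)\le\pi_k(r)+\P(\tau<\infty).
\]
The left side does not depend on $d$, and the last term vanishes as $d\to0$. Integrate in $u_0$ against an invariant measure $\mu$. Invariance and the reverse Fatou lemma give
\[
\mu\big(\|P_Ku\|_{H^{2k}}>r+1\big)\le\pi_k(r).
\]
Letting $K\to\infty$, we find $\mu(\|u\|_{H^{2k}}>r+1)\le\pi_k(r)$. This implies \eqref{eq:reg1} for any $\alpha_0<\alpha$, and \eqref{eq:reg2} under (M1).
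\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:control}]
(1) Suppose that $n-1<\tau\le n$. Apply Lemma \ref{lem:diff} on the intervals $[j,j+1]$, $j<n-1$, and on $[n-1,\tau]$. This gives
\[
\sqrt d\,e^{-\kappa n}\le\|v(\tau)-u(\tau)\|\le Cd\,e^{\Sigma_{0,n}},
\]
so that $\Sigma_{0,n}\ge\frac12|\log d|-C-\kappa n$. Summing the bound of Lemma \ref{lem:drift} over $n$ proves the claim for small $d$. For the remaining $d$ it is trivial.

(2) Only $v$ is involved, so we use Section \ref{sec:moments} with both processes equal to $v$. Let $\rho_j$ be the quantity of Lemma \ref{lem:Hk} on $[j,j+1]$. For $n>n_0\ge0$,
\begin{equation}\label{eq:recursion}
\|v(n)\|_{H^{2k}}\le e^{-2\kappa(n-n_0)}\|v(n_0)\|_{H^{2k}}+C_k\sum_{j=n_0}^{n-1}e^{-2\kappa(n-j)}\rho_j^{p_k}.
\end{equation}
The control lies in $P_NL^2$, so its $H^{2k+2}$ norm is bounded by a constant. By (Q1) and Lemmas \ref{lem:energy} and \ref{lem:rec}, there is $n_0=n_0(v_0)$ such that $\P(\log\rho_j>x)\le C_ke^{-cx^\alpha}$ for all $j\ge n_0$ and $x\ge0$. Outside an event of probability $C_ke^{-c_kx^\alpha}$, we thus have $p_k\log\rho_j\le x+\kappa(n-j)$ for all $n_0\le j<n$. The sum in \eqref{eq:recursion} is then at most $Ce^x$. The first term tends to zero almost surely. This proves the general bound.

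Now assume (M1), and let $\nu>0$ be as in Lemma \ref{lem:flux}. Call a sequence $(Y_n)$ \emph{moderate} if each $Y_n$ has all moments and $\limsup_n\|Y_n\|_{L^p(\P)}\le Cp^C$ for all $p\ge2$, with $C$ independent of $u_0,v_0,d$. Tame sequences are moderate by \eqref{eq:moment}. The property is preserved by sums, powers and convolution with a decaying exponential.

As $v_0$ is smooth, $\Tl_s(v_0)\le C(v_0)s$. Hence, by Lemma \ref{lem:tail}, the sequence
\[
Y_n=\sup_{s\in\mathbb D}\ \sup_{[n,n+1]}s^{-\nu}\Tl_s(v)
\]
is moderate. For \emph{every} $h\in(0,1]$ we may take $\eta_h^2\le Ch^{2\nu}Y_n$ on $[n,n+1]$. The random choice $h_n=c(R_n+Y_n)^{-C}$, with $c$ small and $C$ large, therefore gives $\delta_{h_n}\le\eps_1$. Lemma \ref{lem:H2}, which is pathwise, yields
\[
\|v(n+1)\|_{H^2}\le e^{-2\kappa}\|v(n)\|_{H^2}+C(R_n+Y_n)^C,
\]
together with the corresponding bound for the supremum. So $(\rho_n)$ is moderate. By \eqref{eq:recursion} with $n_0=0$, so is $(\|v(n)\|_{H^{2k}})$. Markov's inequality, with $p$ a small power of $r$, finishes the proof.
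\end{proof}

\section{Uniqueness and mixing}\label{sec:mix}

We now assume (Q2) as well. For probability measures $\mu_1,\mu_2$ on $H^1$, let $\Co_\eps(\mu_1,\mu_2)$ be the infimum of $\P(\|u_1-u_2\|>\eps)$ over their couplings. By the gluing lemma,
\[
\Co_{\eps+\eps'}(\mu_1,\mu_3)\le\Co_\eps(\mu_1,\mu_2)+\Co_{\eps'}(\mu_2,\mu_3).
\]
The cost is lower semicontinuous, so $\Co_\eps$ is convex under mixtures \cite[Theorem 4.8]{Villani}. This allows us to concatenate couplings in time.

\begin{lemma}\label{lem:local}
If $\|u_0-v_0\|\le d\le d_0$, then for every $t\ge0$,
\[
\Co_{\sqrt d\,e^{-\kappa t}}\big(\Pc_t(u_0,\cdot),\Pc_t(v_0,\cdot)\big)\le C\exp\big\{\En(u_0)+\En(v_0)-c|\log d|^\alpha\big\}.
\]
\end{lemma}

\begin{proof}
By (Q2), the control in \eqref{eq:control} is a finite sum $\sum_k\psi_k(t)q_k$, where $\psi$ is adapted and $\int_0^\infty|\psi|^2\d t\le Cd$. By Girsanov's theorem and Pinsker's inequality, the laws of $B$ and $B+\int_0^\cdot\psi$ are within $C\sqrt d$ in total variation. The solution is a measurable function of its initial value and driver (Appendix \ref{app:wp}). So the law of $v(t)$ is within $C\sqrt d$ of $\Pc_t(v_0,\cdot)$. Now apply Lemma \ref{lem:control}(1).
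\end{proof}

\begin{lemma}\label{lem:irr}
For $b,d>0$ there are an integer $T$ and $p_0>0$ such that $\P(\|u(T)\|_{H^1}\le d)\ge p_0$ whenever $u_0$ is smooth and $\|u_0\|_{H^2}\le b$.
\end{lemma}

\begin{proof}
Let $u^0$ be the solution without noise. By \eqref{eq:ito}, $\En(u^0)-1$ decays at least like $e^{-2\gamma t}$. So $\|u^0(T)\|_{H^1}\le d/2$ for some $T=T(b,d)$. By Lemma \ref{lem:H2}, $\sup_{[0,T]}\|u^0\|_{H^2}\le C(b,T)$. The map $F$ is Lipschitz on bounded subsets of $H^2$. Gronwall's inequality in \eqref{eq:y} then gives $\|u(T)-u^0(T)\|_{H^2}\le d/2$, provided $\sup_{[0,T]}\|\zeta\|_{H^4}$ is below a threshold depending only on $b$ and $d$. This event has positive probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mix}]
\textbf{Step 1: one block.} Choose $d_1$ so small that the bound in Lemma \ref{lem:local}, with $d=2d_1$, is at most $\frac12$ for data in the $H^1$ ball of radius $d_1$. By Lemma \ref{lem:rec}, there is $b$ such that $\P(\|u(n)\|_{H^2}\le b)\ge\frac12$ for smooth $u_0$ and $n\ge\V(u_0)^{2/\alpha}$. Take $T$ and $p_0$ from Lemma \ref{lem:irr} for $b$ and $d_1$.

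Let $\ell$ be a large integer and $\eps=e^{-\kappa\ell}$. We claim that, for smooth $v_0,v_0'$ with $\V(v_0),\V(v_0')\le\ell^{\alpha/2}$,
\begin{equation}\label{eq:block}
\Co_\eps\big(\Pc_{2\ell+T}(v_0,\cdot),\Pc_{2\ell+T}(v_0',\cdot)\big)\le\big(1-\tfrac18p_0^2\big)\mathbf 1_{\{\|v_0-v_0'\|>\eps\}}+Ce^{-c\ell^\alpha}.
\end{equation}
If $\|v_0-v_0'\|\le\eps$, this is Lemma \ref{lem:local} with $d=\eps$. Otherwise, run the two solutions independently for time $\ell+T$. With probability at least $p_0^2/4$, both are then in the $H^1$ ball of radius $d_1$. From there we use Lemma \ref{lem:local} for the remaining time $\ell$.

\smallskip
\textbf{Step 2: convergence in $L^2$.} Let $u_0,u_0'\in H^1$ have energies at most $\ell^{\alpha/2}$. Put $v_0=S_su_0$ and $v_0'=S_su_0'$ with $s=e^{-4\ell}$. For large $\ell$ we have $\|v_0-u_0\|\le e^{-\ell}$ and $\V(v_0)\le4\ell$, and likewise for $v_0'$. Define
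\[
t_j=\big\lceil(4\ell)^{2/\alpha}\big\rceil+j(2\ell+T),\qquad a_j=\Co_\eps\big(\Pc_{t_j}(v_0,\cdot),\Pc_{t_j}(v_0',\cdot)\big),\qquad \alpha'=\alpha^2/2 .
\]
At each time $t_j$ both solutions are smooth. By Lemma \ref{lem:rec}, they satisfy $\V\le\ell^{\alpha/2}$ except with probability $Ce^{-c\ell^{\alpha'}}$. So \eqref{eq:block} gives $a_{j+1}\le(1-\frac18p_0^2)a_j+Ce^{-c\ell^{\alpha'}}$, whence $a_\ell\le Ce^{-c\ell^{\alpha'}}$.

Use Lemma \ref{lem:local} to pass from time $t_\ell$ to any $t\ge t_\ell$. Use it again to compare the solutions from $u_0,u_0'$ with those from $v_0,v_0'$. We obtain
\[
\Co_{e^{-c\ell}}\big(\Pc_t(u_0,\cdot),\Pc_t(u_0',\cdot)\big)\le Ce^{-c\ell^{\alpha'}},\qquad t\ge C\ell^{2/\alpha}.
\]
Let $\mu$ be any invariant measure. Integrating in $u_0'$ and using \eqref{eq:mumoment}, we may replace $\Pc_t(u_0',\cdot)$ by $\mu$.

Write $\omega(t)$ for any quantity bounded by $C\exp\{C\En(u_0)-t^\beta\}$, where $C,\beta>0$ may change from line to line. Choose $\ell$ of order $t^{\alpha/2}$. By \eqref{eq:moment}, \eqref{eq:mumoment} and the Cauchy--Schwarz inequality, there is a coupling $(u,u_*)$ of $\Pc_t(u_0,\cdot)$ and $\mu$ such that
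\begin{equation}\label{eq:L2}
\E\|u-u_*\|^2\le\omega(t).
\end{equation}
When $\En(u_0)>\ell^{\alpha/2}$ or $t$ is bounded, \eqref{eq:L2} follows from the moment bounds alone, so it holds in all cases. In particular $\mu$ is unique.

\smallskip
\textbf{Step 3: convergence in $H^1$.} By \eqref{eq:ito},
\[
\frac{\d}{\d t}\E\,\En(u(t))+2\gamma\,\E\,\En(u(t))=\E\,\Psi(u(t)),\qquad
\Psi(u)=2\gamma-\frac\gamma2\|u\|_4^4+\frac12\sum_k\En''(u)(q_k,q_k).
\]
In particular $2\gamma\int\En\,\d\mu=\int\Psi\,\d\mu$. The increments of $\Psi$ and of $\|\cdot\|_4^4$ between $u$ and $u_*$ are bounded by $C(1+\|u\|_{H^1}+\|u_*\|_{H^1})^3\|u-u_*\|$. By \eqref{eq:L2}, their expectations converge to their $\mu$-averages with error $\omega(t)$. Solving the differential equation, we find that the same holds for $\En$, and hence for $\|\nabla u\|^2$. Finally,
\[
\E\|\nabla(u-u_*)\|^2=\E\|\nabla u\|^2-\E\|\nabla u_*\|^2-2\,\E\la\nabla(u-u_*),\nabla u_*\ra .
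\]
On $\{\|u_*\|_{H^2}\le K\}$ the last inner product is at most $K\|u-u_*\|$ in absolute value. By \eqref{eq:reg1}, the complement has probability at most $C\exp\{-(\log K)^{\alpha_0}\}$, and there we use the energy moments. Take $\log K=t^\beta/4$, with $\beta$ from \eqref{eq:L2}. This gives $\E\|u-u_*\|_{H^1}^2\le\omega(t)$, which is the assertion.
\end{proof}

\appendix

\section{Well-posedness}\label{app:wp}

\begin{proof}[Proof of Theorem \ref{thm:wp}]
Pathwise uniqueness is \eqref{eq:lip} with $\lambda=0$. For existence, consider the Galerkin system
\[
\d u_K=\big(i\Delta u_K-iP_KF(u_K)-\gamma u_K\big)\d t+P_K\d\zeta,\qquad u_K(0)=P_Ku_0 .
\]
The finite-dimensional It\^o formula gives \eqref{eq:ito} for $u_K$, with $P_Kq_k$ in place of $q_k$. Hence $\E\sup_{[0,T]}\En(u_K)$ is bounded in $K$ for every $T$. By Fatou's lemma, for almost every realization some subsequence is bounded in $L^\infty(0,T;H^1)$. Along it, $\partial_t(u_K-P_K\zeta)$ is bounded in $L^\infty(0,T;H^{-1})$. By the Arzel\`a--Ascoli theorem, a further subsequence converges in $C([0,T];L^4)$, and the limit solves the equation.

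For each $R$, consider the data $(u_0,Z)\in H^1\times C([0,T];H^4)$ that admit a solution obeying the first bound in \eqref{eq:Reta}. The same compactness argument, together with uniqueness, shows that this set is closed and that the solution depends continuously on such data in $C([0,T];L^2)$. So the solution is a Borel function of the data. By uniqueness it is nonanticipating, and the Markov property follows.

Let $\varphi$ be bounded and Lipschitz on $L^2$. By \eqref{eq:lip} and Lemma \ref{lem:energy}, $\Pc_t\varphi$ is $L^2$-continuous on every ball of $H^1$. Closed balls of $H^1$ are compact in $L^2$. By \eqref{eq:moment}, large balls carry all but a uniformly small part of the mass of $T^{-1}\int_0^T\Pc_t(0,\cdot)\d t$. The Krylov--Bogoliubov argument therefore yields an invariant measure on $H^1$.
\end{proof}

To construct the solution of \eqref{eq:control}, first omit the indicator. The feedback changes the drift of $\En(v)$ by at most $C_N(\En(u)+\En(v))$, so the preceding construction applies. Uniqueness is \eqref{eq:lip} with $\lambda=N$. Define $\tau$ from this solution, and continue after $\tau$ with the solution of \eqref{eq:nls} issued from $v(\tau)$.

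\section{Auxiliary results}\label{app:aux}

We use two results from \cite[Section 2]{BGT}. For $\psi\in C_c^\infty(\mathbb R)$ and $K\ge1$,
\begin{gather*}
\|\psi(K^{-2}\Delta)\|_{L^p\to L^q}\le CK^{3(\frac1p-\frac1q)},\qquad1\le p\le q\le\infty,\\
\|e^{it\Delta}\psi(K^{-2}\Delta)\|_{L^1\to L^\infty}\le C|t|^{-3/2},\qquad |t|\le c/K .
\end{gather*}
The first bound is uniform for $\psi$ in bounded subsets of $C_c^\infty(\mathbb R)$. By the endpoint theorem of Keel and Tao \cite{KT}, the second has the following consequence. If $\partial_tw=i\Delta w+G_1+G_2$ on an interval $I$ with $|I|\le K_j^{-1}$, and $t_0\in I$, then
\begin{equation}\label{eq:KT}
\|\Delta_jw\|_{L^2(I;L^6)}\le C\big(\|\Delta_jw(t_0)\|+\|G_1\|_{L^2(I;L^{6/5})}+\|G_2\|_{L^1(I;L^2)}\big).
\end{equation}
The operators $s\Delta S_s$ are uniformly bounded on $L^p$, $1<p<\infty$. Together with the first bound, this gives
\begin{equation}\label{eq:heatLP}
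\|S_s\Delta_jf\|_p\le C(1+sK_j^2)^{-1}\|\Delta_jf\|_p,\qquad s\le h^2 .
\end{equation}

\begin{lemma}\label{lem:besov}
Uniformly in $h\in(0,1]$,
\begin{gather}
\int_0^{h^2}s^{-1/2}\|S_sf\|_6^2\,\d s\le C[f]_h^2,\label{eq:B1}\\
\|f\|_6^2\le C[f]_h[\Lambda f]_h+Ch^{-1}[f]_h^2 .\label{eq:B2}
\end{gather}
If $w\in C(J;L^2)$ solves $\partial_tw=i\Delta w+G_1+G_2$, then
\begin{equation}\label{eq:B3}
\int_J[w]_h^2\,\d t\le C\Big((|J|+h)\sup_J\|w\|^2+h\|G_1\|_{L^2(J;L^{6/5})}^2+h^2\|G_2\|_{L^2(J;L^2)}^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:heatLP},
\[
s^{1/4}\|S_sf\|_6\le C\sum_j\frac{(sK_j^2)^{1/4}}{1+sK_j^2}\,K_j^{-1/2}\|\Delta_jf\|_6 .
\]
Schur's test with the measure $\d s/s$ gives \eqref{eq:B1}.

Next, $\|\Delta_jf\|_6\le K_j^{1/2}[f]_h$ for all $j$, and $\|\Delta_jf\|_6\le CK_j^{-1/2}[\Lambda f]_h$ for $j\ge1$. Summing the smaller bound over $j\ge1$ and adding the term $j=0$ gives \eqref{eq:B2}.

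For \eqref{eq:B3}, apply \eqref{eq:KT} directly if $|J|\le K_j^{-1}$. Otherwise, divide $J$ into intervals of length between $(2K_j)^{-1}$ and $K_j^{-1}$, and on each choose $t_0$ to minimize $\|\Delta_jw\|$. In both cases,
\[
\|\Delta_jw\|_{L^2L^6}^2\le C\Big(K_j\|\Delta_jw\|_{L^2L^2}^2+\sup_J\|w\|^2+\|G_1\|_{L^2L^{6/5}}^2+K_j^{-1}\|G_2\|_{L^2L^2}^2\Big).
\]
Multiply by $K_j^{-1}$ and sum, using $\sum_j\|\Delta_jw\|^2\le C\|w\|^2$.
\end{proof}

\begin{lemma}\label{lem:L4}
Under {\rm(M1)}, every trajectory on $[0,1]$ satisfies, for $0<r\le1$,
\[
\|S_ru\|_{L^2L^\infty}\le CR^3\log(2/r),\qquad \|\nabla S_ru\|_{L^4L^4}^2\le CR^6r^{-\sigma-1/8}.
\]
\end{lemma}

\begin{proof}
The driver obeys both bounds, so it suffices to consider $y$. Take $h=1$ and $w=\Lambda y$. By \eqref{eq:B3} and \eqref{eq:g}, $K_j^{-1/2}\|\Delta_jw\|_{L^2L^6}\le CR^3$. Since $\|S_r\Delta_jy\|_\infty\le CK_j^{-1/2}\|S_r\Delta_jw\|_6$, summation with \eqref{eq:heatLP} gives the first estimate.

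Let $|J|\le K_j^{-1/2}$. Summing \eqref{eq:KT} over subintervals gives $\|e^{it\Delta}\Delta_jf\|_{L^2(J;L^6)}\le CK_j^{1/4}\|f\|$. Combine the dual estimate with (M1). As $2<4$, the Christ--Kiselev lemma \cite{CK} transfers the resulting bound to the retarded Duhamel integral. Thus
\[
\|\Delta_jw\|_{L^4(J\times M)}\le CK_j^\sigma\big(\sup\|w\|+K_j^{1/4}\|\Lambda g\|_{L^2(J;L^{6/5})}\big)\le CK_j^\sigma R^3 .
\]
Covering $[0,1]$ by such intervals gives $\|\Delta_jw\|_{L^4L^4}\le CK_j^{\sigma+1/8}R^3$. Summation with \eqref{eq:heatLP} gives the second estimate.
\end{proof}

\begin{lemma}\label{lem:elem}
There is $\eps_0=\eps_0(\gamma)>0$ with the following property. Let $b\ge0$, and let $\psi\ge0$ be continuous on $[0,T]$ with
\[
\psi(t)^2+2\gamma\int_a^t\psi^2\le\psi(a)^2+\eps_0(b+\sup\psi)^2,\qquad0\le a\le t\le T .
\]
Then $b+\sup\psi\le2(b+\psi(0))$. If $T=1$, then also $\psi(1)\le e^{-2\kappa}\psi(0)+b$.
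\end{lemma}

\begin{proof}
Let $X=b+\sup\psi$. Taking $a=0$ gives $X\le b+\psi(0)+\sqrt{\eps_0}X$, which is the first claim if $\eps_0\le\frac14$. Taking $t=1$ gives $\psi(a)^2\ge\psi(1)^2-\eps_0X^2$ for all $a$. Inserting this into the hypothesis on $[0,1]$, we find
\[
\psi(1)\le(1+2\gamma)^{-1/2}\psi(0)+2\sqrt{\eps_0}\,(b+\psi(0)).
\]
Since $(1+2\gamma)^{-1/2}<e^{-2\kappa}$, the second claim follows for small $\eps_0$.
\end{proof}

\begin{thebibliography}{99}\footnotesize

\bibitem{Ball} J.~M. Ball. Global attractors for damped semilinear wave equations. \emph{Discrete Contin. Dyn. Syst.} 10, 2004.

\bibitem{Bourgain} J.~Bourgain. Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I. \emph{Geom. Funct. Anal.} 3, 1993.

\bibitem{BFZ} Z.~Brze\'zniak, B.~Ferrario, and M.~Zanella. Ergodic results for the stochastic nonlinear Schr\"odinger equation with large damping. arXiv:2205.13364.

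\bibitem{BGT} N.~Burq, P.~G\'erard, and N.~Tzvetkov. Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds. \emph{Amer. J. Math.} 126, 2004.

\bibitem{BKS} O.~Butkovsky, A.~Kulik, and M.~Scheutzow. Generalized couplings and ergodic rates for SPDEs and other Markov models. \emph{Ann. Appl. Probab.} 30, 2020.

\bibitem{CXZ} Y.~Chen, S.~Xiang, and Z.~Zhang. Exponential mixing for nonlinear Schr\"odinger equations perturbed by bounded degenerate noise. arXiv:2604.05911.

\bibitem{CK} M.~Christ and A.~Kiselev. Maximal functions associated to filtrations. \emph{J. Funct. Anal.} 179, 2001.

\bibitem{CET} P.~Constantin, W.~E, and E.~S. Titi. Onsager's conjecture on the energy conservation for solutions of Euler's equation. \emph{Comm. Math. Phys.} 165, 1994.

\bibitem{DO} A.~Debussche and C.~Odasso. Ergodicity for a weakly damped stochastic non-linear Schr\"odinger equation. \emph{J. Evol. Equ.} 5, 2005.

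\bibitem{GMN} N.~E. Glatt-Holtz, V.~R. Martinez, and H.~D. Nguyen. Existence and higher regularity of statistically steady states for the stochastic Coleman--Gurtin equation. arXiv preprint, November 2024.

\bibitem{GMR} N.~Glatt-Holtz, V.~R. Martinez, and G.~H. Richards. On the long-time statistical behavior of smooth solutions of the weakly damped, stochastically-driven KdV equation. arXiv:2103.12942.

\bibitem{Goubet} O.~Goubet. Asymptotic smoothing effect for a weakly damped nonlinear Schr\"odinger equation in $T^2$. \emph{J. Differential Equations} 165, 2000.

\bibitem{HMS} M.~Hairer, J.~C. Mattingly, and M.~Scheutzow. Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations. \emph{Probab. Theory Related Fields} 149, 2011.

\bibitem{IO} P.~Isett and S.-J. Oh. A heat flow approach to Onsager's conjecture for the Euler equations on manifolds. \emph{Trans. Amer. Math. Soc.} 368, 2016.

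\bibitem{KT} M.~Keel and T.~Tao. Endpoint Strichartz estimates. \emph{Amer. J. Math.} 120, 1998.

\bibitem{LLS} R.~Liu, K.~Lu, and L.~Shi. Polynomial mixing for the 3D damped cubic nonlinear Schr\"odinger equation with degenerate noise. arXiv:2609.08645.

\bibitem{NP} V.~Nersesyan and T.~Pan. Polynomial mixing for the weakly damped stochastic nonlinear Schr\"odinger equation on the whole space. arXiv:2609.08935.

\bibitem{NS} H.~D. Nguyen and K.~Seong. Polynomial mixing for the stochastic Schr\"odinger equation with large damping in the whole space. arXiv:2512.24599.

\bibitem{PTV} F.~Planchon, N.~Tzvetkov, and N.~Visciglia. On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds. \emph{Anal. PDE} 10, 2017.

\bibitem{Shatah} J.~Shatah. Normal forms and quadratic nonlinear Klein--Gordon equations. \emph{Comm. Pure Appl. Math.} 38, 1985.

\bibitem{Villani} C.~Villani. \emph{Optimal Transport: Old and New}. Springer, 2009.

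\end{thebibliography}

\end{document}
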